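\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HZ}{H_{\Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{introcells}{Theorem \ref{thm cells}}
\newtheorem*{intrococentre}{Theorem \ref{thm cocentre}}
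\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\title{On Lusztig's conjecture on two-sided cells\\ and finite parabolic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every two-sided Kazhdan--Lusztig cell of a Coxeter group of finite rank meets a finite standard parabolic subgroup. This is the equal-parameter case of a conjecture of Lusztig. We deduce it from a statement about the asymptotic Hecke algebra $J$: in the cocentre of $J$, the class of every distinguished involution comes from the finite parabolic subgroups. We also show that, away from finitely many values of the parameter, the cell ideals of the Hecke algebra are idempotent and the Hecke algebra has the same Hochschild homology as $J$. The proof realizes twice the $a$-function as the degree of a line bundle on the projective line of Hecke parameters.
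\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Cells and finite parabolic subgroups}
Let $(W,S)$ be a Coxeter system with $S$ finite. Kazhdan and Lusztig \cite{KL} partitioned $W$ into two-sided cells. When $W$ is an affine Weyl group, Lusztig \cite{CellsIV} matched these cells with the unipotent classes of the dual group, and showed that each of them meets a finite standard parabolic subgroup. In \cite[13.12]{Lus} he conjectured that the last statement is true for every Coxeter group, and observed that there would then be only finitely many two-sided cells.

Beyond affine type there is no dual group, and progress has come from families in which the cells can be written down. Xie \cite{Xie} described them for right-angled groups and for groups with complete Coxeter graph, and Gao--Xie \cite{GX} did so in rank $3$. For general $W$, Chen--Hu \cite{CH} recently proved that the $a$-function is bounded, and Hu--Xue \cite{HX} proved that its largest value is attained on a finite parabolic subgroup. We treat all cells of all $W$.

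\begin{introcells}
Let $(W,S)$ be a Coxeter system of finite rank. Every two-sided cell of $W$ meets a finite standard parabolic subgroup.
\end{introcells}

We work with equal parameters throughout. The setting of \cite{Lus} allows other weight functions, and we prove nothing about those, because we use positivity. We do not assume that $W$ is crystallographic.

Let $J=\bigoplus_w\C t_w$ be the asymptotic Hecke algebra of $W$, and let $J_I$ be that of $W_I$. Theorem \ref{thm cells} is a consequence of

\begin{intrococentre}
For every distinguished involution $d\in W$ we have
\[
t_d\in[J,J]+\sum_{I\subset S,\ W_I\text{ finite}}J_I .
\]
\end{intrococentre}

\subsection{The $a$-function as a degree}
Let $H$ be the Hecke algebra over $\C[v^{\pm1}]$. In Section \ref{section infinity} we define its fibre $A$ at $v=\infty$, using the operator norm of the regular representation. The algebra $A$ is filtered by the $a$-function, with associated graded algebra $J$. In Section \ref{section cocentre} we show that $t_d$ lifts to an idempotent of $A$ whose class in $\HH_0(A)$ comes from finite parabolic subgroups. This alone is not enough. The class could be a combination of classes with smaller $a$-values whose leading terms cancel.

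To exclude this we use all values of $v$. The layer of $H$ with $a$-value $b$ acts on a left and on a right cell module. The pairing between these modules has a pole of order $b$ at each of $v=0$ and $v=\infty$. So the two modules are dual on $\mathbb{P}^1$ only up to a line bundle of degree $2b$. Comparing the two actions gives, in Section \ref{section degree}, an operator $\Theta$ on $\HH_*(A)$ which commutes with induction from finite parabolic subgroups and equals $2b$ on the $b$-th layer. Its eigenspaces separate the layers.

This argument needs the pairings to be surjective at every $v\in\C^\times$, which fails for $H$ at roots of unity. In Section \ref{section endomorphism} we replace $H$ by an endomorphism algebra $\Lambda$, and in Section \ref{section full} we prove surjectivity for $\Lambda$, by an induction over reflection subgroups.

Several of our tools have known models. Hecke endomorphism algebras with cell filtrations, and their relation to rational Cherednik algebras, were studied for finite groups by Du--Parshall--Scott \cite{DPS}; see also \cite{GGOR,CGG}. The use of supports of codimension two in Proposition \ref{prop admissible} follows \cite{Losev,RSVV}. The reduction modulo $p$ in Proposition \ref{prop local} is the method of Zalesskii \cite{Zal} and Bass \cite{Bass}. The comparison of Bruhat intervals with those of a reflection subgroup in Section \ref{section full} is in the manner of Dyer \cite{Dyer91}.

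\subsection{Other applications}
In Section \ref{section applications} we bound the number of two-sided cells by the number of conjugacy classes of elements of finite order. We also show that the cell ideals of $H$ are idempotent, and that $H$ and $J$ have the same Hochschild homology, at each value of $v$ where the finite parabolic subalgebras are semisimple. For affine Weyl groups, results of this kind are due to Xi \cite{Xi} for simple modules, Baum--Nistor \cite{BN} for periodic cyclic homology, Bezrukavnikov--Dawydiak--Dobrovolska \cite{BDD} for cocentres, and Dawydiak \cite{Daw} for Hochschild homology in type $A$.

\section{Generalities on Hecke algebras, cells, and Hochschild homology}

\subsection{Hecke algebras and asymptotic Hecke algebras}
\label{subsection conventions}
Let $\Phi$ be the root system of the standard geometric representation of $W$, and put $\Inv(w)=\{\beta>0: w^{-1}\beta<0\}$. We write $\leq$ for the Bruhat order. We call $x$ a \emph{prefix} of $w$ if $\ell(w)=\ell(x)+\ell(x^{-1}w)$, that is, if $\Inv(x)\subset\Inv(w)$. A subset $I\subset S$ is \emph{spherical} if $W_I$ is finite. A subscript $I$ marks objects attached to $W_I$.

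Let $\HZ$ be the Hecke algebra over $\Z[v^{\pm1}]$, with basis $T_w$ and $T_s^2=1+\xi T_s$, where $\xi=v-v^{-1}$. Put $R=\C[v^{\pm1}]$ and $K=\C(v)$, and let $H$ and $H_K$ be the Hecke algebras over $R$ and $K$. Let $h\mapsto h^\flat$ be the anti-involution $T_w\mapsto T_{w^{-1}}$. The Kazhdan--Lusztig basis consists of the bar-invariant elements $c_w\in T_w+\sum_{y<w}v^{-1}\Z[v^{-1}]T_y$. Write $c_xc_y=\sum_zh_{x,y,z}c_z$. The preorders $\leq_L,\leq_R,\leq_{LR}$ are normalized so that $h_{x,y,z}\neq0$ implies $z\leq_Rx$ and $z\leq_Ly$.

By \cite{CH} (see also \cite{HX}) there is an integer $N$ such that all coefficients of all products $T_xT_y$ have degree at most $N$ in $v$. By \cite{EW}, $h_{x,y,z}\in\Z_{\geq0}[v^{\pm1}]$. Hence Lusztig's properties P1--P15 hold \cite[Ch.~15]{Lus}. We recall the consequences that we use.

The \emph{level} of $z$ is $a(z)=\max_{x,y}\deg h_{x,y,z}\leq N$. It may be computed in any standard parabolic subgroup containing $z$. If $x\leq_{LR}y$ then $a(x)\geq a(y)$. If $x$ and $y$ have the same level and are comparable in one of the three preorders, then they are equivalent in it.

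The coefficient of $t_z$ in $t_xt_y$ is the coefficient of $v^{a(z)}$ in $h_{x,y,z}$. The algebra $J$ is the direct sum of ideals $J_\cc$ indexed by the two-sided cells. Let $J_b$ be the sum of those of level $b$. Each right cell contains a unique distinguished involution $d$, and $t_dt_w$ equals $t_w$ if $w\sim_Rd$ and is zero otherwise. The sum of the coefficients of the $t_d$ with $d\in\cc$ distinguished is a trace $\tau_\cc$ on $J$. In general there are infinitely many right cells, and $J$ has no unit.

For $X\subset W$ let $H_X$ be the span of the $c_w$ with $w\in X$. A \emph{based module} is a quotient $H_X/H_{X'}$ of one-sided modules over $H$ or $H_I$. The $c_w$ of level at least $b$ span an ideal $H_{\geq b}$. For any algebra $B$ with a decreasing filtration by ideals $B_{\geq b}$, we write
\[
B_{>b}=B_{\geq b+1},\qquad B_b=B_{\geq b}/B_{>b},\qquad B_{\leq b}=B/B_{>b},\qquad B_{<b}=B/B_{\geq b}.
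\]
Identify the $R$-module $H_b$ with $J_b\otimes R$ by $c_w\mapsto t_w$. Taking a leading coefficient in P15 gives:
\begin{equation}
\label{eqn P15}
\text{the left action of $H$ on $H_b$ commutes with right multiplication by $J_b$,}
\end{equation}
and likewise with left and right exchanged.

\subsection{Restriction to a finite parabolic subgroup}
Let $V$ be the complex vector space with basis $W$. Identify $H$ with $V\otimes R$ by $c_w\mapsto w$, and let $\lambda(h)\in\End(V)\otimes R$ be left multiplication by $h$. Then
\[
\lambda(c_s)=(v+v^{-1})D_s+\mu_s,\qquad \mu_s=D_s\mu_s(1-D_s),
\]
where $D_s$ is the coordinate projection onto $\{w:sw<w\}$ and $\mu_s\in\End(V)$.

Let $I$ be spherical. Write the elements of $W$ as $uy$, with $u\in W_I$ and $y$ minimal in $W_Iy$. Let $J_I$ act on $V$ through left multiplication on $t_u$, leaving $y$ unchanged. Let $1_b$ be the unit of $J_{I,b}$. By \eqref{eqn P15}, $h\in H_I$ acts on $H_{I,b}$ as left multiplication by an element $\phi_b(h)\in J_{I,b}\otimes R$. The next lemma is a form of a result of Geck \cite{Geck}.

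\begin{lem}
\label{lem triangular}
For $h\in H_I$ we have $1_b\lambda(h)1_{b'}=0$ if $b<b'$, and $1_b\lambda(h)1_b=\phi_b(h)$.
\end{lem}
\begin{proof}
The left $H_I$-module $H_{I,\geq b}H$ is bar-stable. It has the basis $c_uT_y$ with $a(u)\geq b$, on which the bar involution is unitriangular. So it has a canonical basis, and by uniqueness this consists of the $c_{uy}$ with $a(u)\geq b$. This proves the first claim. On the subquotient $H_{I,b}\otimes_{H_I}H$, left multiplication by $t_x\in J_{I,b}$ on the first factor is well defined by \eqref{eqn P15}. It commutes with the bar involution and has an integer matrix in the basis $c_u\otimes T_y$. By uniqueness it has the same matrix in the basis $c_{uy}$.
\end{proof}

\subsection{Morita contexts}
Hochschild homology is taken over $\C$ unless we say otherwise. For an algebra $B$, possibly without unit, let $C(B)$ be the complex $B^{\otimes(n+1)}$ with the Hochschild differential, and let $\HH_*(B)$ be its homology. Recall that $B$ is \emph{H-unital} if its bar complex is acyclic. By \cite{Wod}, H-unital algebras are closed under extensions, and an extension of H-unital algebras gives a long exact sequence in $\HH_*$.

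In this subsection $J$ denotes any algebra with orthogonal idempotents $t_i$ such that $J=\bigoplus t_iJt_j$, and modules are nondegenerate. A \emph{context} consists of a projective right $J$-module $P$, a left $J$-module $P'$, and a bimodule map $\langle\ ,\ \rangle\colon P'\otimes_\C P\to J$. It defines an algebra $P\otimes_JP'$ with $(p\otimes p')(q\otimes q')=p\langle p',q\rangle\otimes q'$. The context is \emph{full} if the bimodule map is onto.

\begin{lem}
\label{lem Morita}
The algebra $B$ of a full context is H-unital. There is an isomorphism $\HH_*(B)\simeq\Tor_*^{J\otimes J^\op}(J,J)$, natural for morphisms of full contexts.
\end{lem}
\begin{proof}
Put $E=P'\otimes_\C P$. Applying the pairing to one factor at a time makes the powers $E^{\otimes_J(n+1)}$ into a complex $E_\bullet$ with an augmentation to $J$. A right $J$-linear section of $E\to J$ gives a right $J$-linear contraction of the augmented complex. Tensor with $P'$ on the right, and then with the flat module $P$ on the left. The result is the bar complex of $B$, which is therefore acyclic. Also $C(B)=E_\bullet\otimes_{J\otimes J^\op}J$. Each term of $E_\bullet$ has the form $X\otimes_\C P$, and $\Tor_i^{J\otimes J^\op}(X\otimes_\C P,J)=\Tor_i^J(P,X)=0$ for $i>0$.
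\end{proof}

Let $\mathcal{K}(P)=P\otimes_JJ\Hom_J(P,J)$ be the algebra of finite rank endomorphisms of a projective module $P$. If an algebra $B$ acts on $P$ through $\mathcal{K}(P)$, we have maps $B\to\mathcal{K}(P\oplus J)\leftarrow J$. The second is an isomorphism on $\HH_*$ by Lemma \ref{lem Morita}. We obtain a \emph{trace map}
\[
\tr_P\colon\HH_*(B)\to\HH_*(J).
\]
It is unchanged if we add to $P$ a summand on which $B$ acts by zero. By Lemma \ref{lem Morita}, it is the identity for $B=P=J$, and an isomorphism for the algebra of a full context.

\section{The Hecke algebra at $v=\infty$}
\label{section infinity}

\subsection{The operator norm}
Let $\Oo_\infty,\Oo_0\subset K$ be the local rings at $\infty$ and $0$. Let $H^\circ\subset H_K$ consist of the $h$ for which left multiplication has matrix entries in $\Oo_\infty$. Let $h_\infty\in\End(V)$ be the value of this matrix at $v=\infty$. We may use either basis, $T_w$ or $c_w$, for these definitions. The first shows that $H^\circ$ is stable under $\flat$, and that $(h^\flat)_\infty$ is the transpose of $h_\infty$. Since products $T_xT_y$ have bounded degree, $KH^\circ=H_K$. Put
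\[
H^\circ_{\geq b}=H^\circ\cap KH_{\geq b},\qquad A=\{h_\infty:h\in H^\circ\},\qquad A_{\geq b}=\{h_\infty:h\in H^\circ_{\geq b}\}.
\]

Let $V_b\simeq J_b$ be the span of the elements of level $b$. The algebra $A$ preserves each $\bigoplus_{c\geq b}V_c$ and is closed under transposition. Hence it preserves each $V_b$. Its action there commutes with right multiplication by $J_b$.

The operators in $A$ are local in the following sense.

\begin{lem}
\label{lem locality}
Given finitely many $h\in H^\circ$, there are a finite set $\Psi$ of positive roots, containing the simple roots, and a finite set $L\subset W$, with the following properties.
\begin{enumerate}
\item[(a)] For each given $h$, we have $h_\infty(w)=\sum_xa_x\,xw$ with coefficients $a_x\in\C$ depending only on $\Inv(w)\cap\Psi$.
\item[(b)] Every $w$ has a prefix $w_1\in L$ with $\Inv(w_1)\cap\Psi=\Inv(w)\cap\Psi$.
\end{enumerate}
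\end{lem}
\begin{proof}
The product $T_yT_w$ is a combination of the $T_{xw}$ with $x\leq y$. The coefficients depend only on the signs of the roots $w^{-1}x^{-1}\alpha_s$ for $x\leq y$. So (a) holds for all sufficiently large $\Psi$. Take $\Psi$ to be the finite set of $m$-small roots with $m$ large; these sets exhaust the positive roots. By \cite[Thm.~1.1]{DFHM}, among the elements with a given value of $\Inv(w)\cap\Psi$ there is a unique shortest one $w_1$, and $\Inv(w_1)$ lies in the convex cone spanned by $\Inv(w_1)\cap\Psi$. Thus $\Inv(w_1)\subset\Inv(w)$.
\end{proof}

A \emph{cone} is a set $X=\{w: w\leq_Rx\text{ for some }x\in F\}$ with $F\subset W$ finite. It has level $\geq b$ if all its elements do. Let $p_X\in\End(V)$ be the coordinate projection onto $X$. A cone of level $\geq b$ is \emph{good} if $p_X=(\tilde p_X)_\infty$ for some $\tilde p_X\in\HZ\cap H^\circ_{\geq b}$.

\begin{prop}
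\label{prop A}
\begin{enumerate}
\item[(a)] For $x$ of level $b$ there is $\tilde t_x\in\HZ\cap H^\circ$ with $\tilde t_x\equiv v^{-b}c_x\bmod H_{>b}$. We have $H^\circ_b=v^{-b}J_b\otimes\Oo_\infty$ as modules, and $A_b=J_b$ as algebras.
\item[(b)] Every finite set $F$ of elements of level $\geq b$ lies in a good cone of level $\geq b$.
\item[(c)] Let $d$ be distinguished of level $b$, and let $X_d$ be the cone it generates. There is a good cone $Z$ of level $>b$ such that $\tilde t_d\in H_{X_d\cup Z}$ and $(\tilde t_d)_\infty(1-p_Z)=p_{X_d\setminus Z}$, and all elements of $X_d\setminus Z$ have the same left descents as $d$.
\end{enumerate}
\end{prop}
\begin{proof}
We use descending induction on $b$; for $b>N$ there is nothing to prove. First suppose that $h_\infty$ vanishes on $V_c$ for all $c\leq b$. By Lemma \ref{lem locality}, $h_\infty(w)=0$ unless the prefix $w_1$ has level $>b$. Since $w\leq_Rw_1$, the inductive hypothesis gives a good cone $Z$ of level $>b$ with
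\begin{equation}
\label{eqn support}
h_\infty=h_\infty p_Z\in A_{>b}.
\end{equation}

(a) Let $h\in\HZ$ be congruent to $v^{-b}c_x$ modulo $H_{>b}$. Its matrix on $H_{\leq b}$ has entries in $\Oo_\infty$. Let $k\geq0$ be minimal with $v^{-k}h\in H^\circ$. If $k>0$, then \eqref{eqn support} applies to $v^{-k}h$, and replacing $h$ by $h(1-\tilde p_Z)$ lowers $k$. This produces $\tilde t_x$, whose reduction acts on $V_b$ as $t_x$. A nonzero element of $J_b$ acts nontrivially on $J_b$. Considering leading terms, we conclude that $H^\circ_b$ is no larger than $v^{-b}J_b\otimes\Oo_\infty$. So restriction to $V_b$ maps $A_{\geq b}$ onto $J_b$, and the kernel is $A_{>b}$ by \eqref{eqn support}.

(b), (c) Let $\mathcal{D}$ be the set of distinguished involutions in the right cells of level $b$ that meet $F$. Let $X$ be the cone generated by $\mathcal{D}$, and put
\[
h=\sum_{d\in\mathcal{D}}\tilde t_d=v^{-b}\sum_{d\in\mathcal{D}}c_d+h',\qquad h'\in H_{>b}.
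\]
Apply Lemma \ref{lem locality} to $h$ and $h^\flat$. Choose a good cone $Z$ of level $>b$ which contains all elements of $F\cup L$ of level $>b$, and such that $h'\in H_Z$.

Let $w\notin Z$. Then $a(w_1)\leq b$. So $h_\infty$ and its transpose both fix $w$ if $w_1\sim_Rd$ for some $d\in\mathcal{D}$, and both kill $w$ otherwise. In the first case $w\in X$, and $w$ has the same left descents as $d$.

Conversely, suppose that $w\notin Z$ and $w\leq_Rd$ with $d\in\mathcal{D}$. By positivity $h_{d,z,w}\neq0$ for some $z$. This polynomial is bar-invariant, so its degree is at least $0$. As $\deg h_{d,d,d}=b$, the coefficient of $c_w$ in $c_dc_dc_z$ has degree at least $b$. All the coefficients of $c_dc_z$ on elements outside $Z$ have degree at most $b$, and we now choose $z$ more carefully. We claim that there is $y$ with $\deg h_{d,y,w}\geq b$. This holds for $w=d$, with $y=d$. Suppose it holds for $w'$ and $y'$, and that $c_w$ occurs in $c_{w'}c_s$ with $w\neq w'$. Then $w's>w'$, and so $y's>y'$ because $w'\leq_Ly'$. Hence $c_{y'}c_s$ is a nonnegative integer combination of basis elements $c_y$. By positivity the coefficient of $c_w$ in $c_dc_{y'}c_s$ has degree at least $b$, so one of these $y$ works for $w$. The claim follows by induction along a chain from $d$ to $w$.

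Now $h'c_y\in H_Z$, so by positivity $w$ occurs in $h_\infty(y)$. Thus the transpose of $h_\infty$ does not kill $w$, and we are in the first case.

Therefore $h_\infty(1-p_Z)=p_{X\setminus Z}$. This proves (c), and $h(1-\tilde p_Z)+\tilde p_Z$ shows that $X\cup Z$ is good.
\end{proof}

For a finite Coxeter group, $A$ commutes with right multiplication on $V=J$, so $A=J$ by (a). For spherical $I$ we have $H_I^\circ\subset H^\circ$, since $H=\bigoplus_yH_IT_y$. Thus the action of $J_I$ on $V$ used in Lemma \ref{lem triangular} is an embedding $J_I\subset A$. It respects the filtrations, and on the layers it is the inclusion $J_{I,b}\subset J_b$.

\subsection{An algebra containing the $W$-graph}
We enlarge $A$ so that it contains the $\mu_s$, without changing its Hochschild homology. Put $\M=\End(V)$. By Proposition \ref{prop A}(b), $A_{\geq b}\M$ consists of the operators with image in the span of a cone of level $\geq b$. Define
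\[
\Omega=\{\omega\in\M:\ \omega A_{\geq b}\subset A_{\geq b}+A_{>b}\M\text{ for all }b\},\qquad
\Omega_{\geq b}=\Omega\cap A_{\geq b}\M=A_{\geq b}\Omega.
\]
Elements of $\Omega$ preserve each $A_{\geq b}\M$ under left multiplication. It follows that $\Omega$ is an algebra containing $A$, that the $\Omega_{\geq b}$ are two-sided ideals, and that $A\cap\Omega_{\geq b}=A_{\geq b}$. In the layer $\Omega_b$ we have $J_b\Omega_b=\Omega_b$ and $\Omega_bJ_b=J_b$. So $\Omega_b=J_b\otimes_{J_b}\Omega_b$ is the algebra of a full context. By Lemma \ref{lem Morita} and the five lemma,
\begin{equation}
\label{eqn A Omega}
\HH_*(A_{\geq i}/A_{>j})\xrightarrow{\ \sim\ }\HH_*(\Omega_{\geq i}/\Omega_{>j})\qquad(i\leq j).
\end{equation}

\begin{prop}
\label{prop Omega}
We have $\lambda(H_{\geq b})\subset\Omega_{\geq b}\otimes R$ and $\lambda(H^\circ_{\geq b})\subset\Omega_{\geq b}\otimes\Oo_\infty$.
\end{prop}
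\begin{proof}
The coefficients of $\lambda(c_x)$ have image in the span of the cone generated by $x$, and $D_s=(v^{-1}c_s)_\infty\in A$. So it suffices to show that $\mu_s\in\Omega$. We check the defining condition by descending induction on $b$. Let $d$ and $Z$ be as in Proposition \ref{prop A}(c), and put $q=p_{X_d\setminus Z}$. These operators $q$ generate $A_{\geq b}$ as a right ideal modulo $A_{>b}$, so it is enough to treat $\mu_sq$. If $sd<d$ then $\mu_sq=0$.

Suppose $sd>d$. Then $c_sc_d=\sum m_zc_z$ with $m_z\in\Z$. Put $g=\sum_{a(z)=b}m_z\tilde t_z\in H^\circ_{\geq b}$, so that $c_s\tilde t_d-g\in H_{>b}$. By induction there is a good cone $Z'$ of level $>b$ such that $H_{Z'}$ contains $c_s\tilde t_d-g$ and $c_sH_Z$. For $w\in X_d\setminus Z$ we have
\[
\tilde t_dc_w\in c_w+\sum_{u\in X_d\setminus Z}v^{-1}\Z[v^{-1}]c_u+H_Z .
\]
All these $u$ satisfy $su>u$, so $c_sc_u$ has constant coefficients. Multiplying by $c_s$ and setting $v=\infty$ modulo $H_{Z'}$ gives $(1-p_{Z'})(\mu_s-g_\infty)q=0$. Hence $\mu_sq\in g_\infty q+A_{>b}\M$.
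\end{proof}

The action of $\Omega$ on its subquotient $J_b$ is its action on the subquotient $V_b$ of $V$. Through $\lambda$ it gives the left $H$-module $H_b$.

For spherical $I$, let $\Omega_I\subset\Omega$ be generated by $J_I$ and the $\mu_s$ with $s\in I$. By Lemma \ref{lem triangular},
\begin{equation}
\label{eqn OmegaI}
\Omega_I=J_I\oplus\bigoplus_{b>b'}1_b\Omega_I1_{b'} .
\end{equation}
Filter it by the ideals $J_{I,\geq b}\Omega_I$. Then \eqref{eqn A Omega} and Proposition \ref{prop Omega} hold with $H_I,J_I,\Omega_I$ in place of $H,A,\Omega$.

\section{The cocentre}
\label{section cocentre}

\subsection{Class polynomials}
We use the following theorem of Marquis \cite{Mar}, which is due to Geck--Pfeiffer and He--Nie for finite and affine groups. Every $w\in W$ can be brought to an element of minimal length in its conjugacy class $C$ by steps $w\mapsto sws$ that do not increase length. Any two elements of minimal length in $C$ are strongly conjugate, so their $T_w$ have the same image $T_C$ in $\HZ/[\HZ,\HZ]$. The first statement also holds for twisted conjugacy classes in finite Coxeter groups \cite{HN12}. Modulo commutators with $T_s$,
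\begin{equation}
\label{eqn reduction}
T_w\equiv T_{sws}\ \text{ if }\ell(sws)=\ell(w),\qquad
T_w\equiv T_{sws}+\xi T_{sw}\ \text{ if }\ell(sws)<\ell(w).
\end{equation}
So the $T_C$ span the cocentre.

An element $x$ is \emph{straight} if $\ell(x^n)=n\ell(x)$ for all $n\geq1$. Call $(I,x)$ a \emph{straight pair} if $I$ is spherical, $x$ is straight, and $x$ permutes the simple roots of $I$. For $w\in C$ put $\nu(C)=\lim\ell(w^n)/n$. We include a proof of the following normal form; compare \cite{HN14,Mar}.

\begin{lem}
\label{lem normal form}
Every conjugacy class meets $W_Ix$ for some straight pair $(I,x)$. If $u\in W_I$ has minimal length among the elements $g^{-1}u(xgx^{-1})$, $g\in W_I$, then $ux$ has minimal length in its class $C$, and $\nu(C)=\ell(x)$.
\end{lem}
\begin{proof}
For $w$ of finite order take $x=1$. Otherwise choose an axis of $w$ in the Davis complex, and a point $p$ on it such that every wall through $p$ contains the axis. After conjugating, $p$ lies in the fundamental chamber and has stabilizer $W_I$. Then $w$ normalizes $W_I$, and the minimal element $x$ of $W_Iw$ permutes the simple roots of $I$. The walls separating the chambers $1$ and $x^n$ are those crossing the axis between $p$ and $w^np$. So $x$ is straight.

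For the second claim put $w=ux$, and count the walls separating two chambers $g$ and $wg$. Projection to the arrangement of $W_I$ shows that at least $\ell(u)$ of them are walls of $W_I$. Let $m$ be the number of the others. The walls of $W_I$ are permuted by $w$, so $nm\geq\ell(g^{-1}w^ng)-O(1)=n\ell(x)-O(1)$. Thus $m\geq\ell(x)$.
\end{proof}

Part (a) of the next proposition is due to He--Schremmer \cite{HS} for crystallographic $W$.

\begin{prop}
\label{prop class}
\begin{enumerate}
\item[(a)] The $T_C$ form a basis of $\HZ/[\HZ,\HZ]$. Write $h\equiv\sum_Cf_C(h)T_C$.
\item[(b)] We have $\deg f_C(T_w)\leq2N$ for all $C$ and $w$.
\item[(c)] If $(I,x)$ is a straight pair, then $f_C$ vanishes on $H_IT_x$ unless $\nu(C)=\ell(x)$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) The $T_C$ are independent at $v=1$. So it suffices to show that the cocentre of $H_\Q=\HZ\otimes\Q$ has no $(v-1)$-torsion. Equivalently, $\HH_1(H_\Q)\to\HH_1(\Q[W])$ should be onto, where the first group is taken over $\Q[v^{\pm1}]$ and the second over $\Q$. By \cite{Bur}, the target is spanned by the cycles $wg^{-1}\otimes g$ with $wg=gw$. The class of this cycle is additive in $g$ and invariant under simultaneous conjugation. By Lemma \ref{lem normal form} some power of $g$ is conjugate to a straight element, so we may assume that $g$ is straight. The integers $\ell(wg^n)-n\ell(g)$ are nonincreasing and bounded below. Hence $T_{wg^n}T_g=T_{wg^{n+1}}=T_gT_{wg^n}$ for large $n$. Then $T_{wg^n}T_g^{-n-1}\otimes T_g$ is a cycle lifting the given one.

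(b) Fix $u$ of minimal length in its class. The coefficient of $T_w$ in $T_yT_uT_{y^{-1}}$ lies in $\Z_{\geq0}[\xi]$. Let $\delta(w)\in\{-\infty,0,\dots,2N\}$ be its largest degree as $y$ varies. For $y<sy$, the sum of the terms for $y$ and $sy$ has the form $z+T_szT_s$, which commutes with $T_s$. So the coefficients of this sum satisfy the relations \eqref{eqn reduction}. By positivity, $\delta(w)=\delta(sws)$ in the first case of \eqref{eqn reduction}, and $\delta(w)=\max(\delta(sws),1+\delta(sw))$ in the second. Also $\delta(u)\geq0$. Thus a branch of the reduction that leads from $w$ to $u$ picks up at most $\delta(w)\leq2N$ factors of $\xi$.

(c) Reduce by conjugation inside $W_I$, using the twisted statement from \cite{HN12}, and apply Lemma \ref{lem normal form}.
\end{proof}

\subsection{Classes of cones}

\begin{prop}
\label{prop local}
If $X$ is a good cone, then $p_X\in[A,A]+\sum_IJ_I$, with $I$ running over the spherical subsets.
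\end{prop}
\begin{proof}
Start with $\tilde p_X$ and iterate $h\mapsto3h^2-2h^3$. We obtain $h\in\HZ\cap H^\circ$ with $h_\infty=p_X$ and $h^2-h\in v^{-3N-1}H^\circ$. For any prime $p$, the coefficients of $h^p-h$ then have degree less than $-3N$. So $\deg f_C(h^p-h)<-N$ by Proposition \ref{prop class}(b).

Modulo $p$, the $p$-th power map is a well-defined additive map on the cocentre. By Lemma \ref{lem normal form}, each $T_{C'}$ is represented by an element of $H_IT_x$ for a straight pair $(I,x)$. Its $p$-th power lies in $H_IT_{x^p}$. By Proposition \ref{prop class}(c), $f_C(h^p)\equiv0\bmod p$ unless $p$ divides $\nu(C)$. Letting $p$ vary, we find
\begin{equation}
\label{eqn small}
\deg f_C(h)<-N\quad\text{whenever }\nu(C)>0 .
\end{equation}

Let $\psi$ be a trace on $A$ vanishing on all $J_I$. By \eqref{eqn A Omega} it extends to a trace on $\Omega$, and by \eqref{eqn OmegaI} the extension vanishes on all $\Omega_I$. So $\chi=\psi\circ\lambda$ is an $R$-valued trace on $H$ that vanishes on all $H_I$ with $I$ spherical. In particular $\chi(T_C)=0$ if $\nu(C)=0$. Also $\deg\chi(T_w)\leq N$ for all $w$. By \eqref{eqn small}, $\deg\chi(h)<0$. But the constant term of $\chi(h)$ is $\psi(p_X)$.
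\end{proof}

\section{Hecke endomorphism algebras}
\label{section endomorphism}

\subsection{Finite Coxeter groups}
Let $I$ be spherical. A short exact sequence of $H_I$-modules is \emph{tight} if it remains exact on taking the kernel of $T_s-v$, for each $s\in I$. This kernel is $\Hom_{H_I}(H_Ic_s,-)$. Let $\mathcal{C}_I$ be the smallest class of left $H_I$-modules that contains the $H_{I,b}$ and is closed under direct sums, direct summands and tight extensions. We use the same notation for right modules.

Let $Y$ be a left $H_I$-lattice, that is, a module free of finite rank over $R$. Put $Y^\vee=\Hom_{H_I}(Y,H_I)$. Since $H_I$ is a symmetric algebra, $Y^{\vee\vee}=Y$. Over $K$ the module $Y$ is projective; choose dual bases $y_i$ and $y_i^\vee$ for it. If $m$ and $m'$ are module maps from $Y^\vee$ and $Y$ to $H$, or to a layer of $H$ or $H_I$, put
\begin{equation}
\label{eqn product}
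m\cdot m'=\sum_im(y_i^\vee)\,m'(y_i),
\end{equation}
computed after tensoring with $K$.

\begin{dfn}
The lattice $Y$ is \emph{admissible} if
\begin{enumerate}
\item[Y1.] $\Hom_{H_I}(Y,-)$ and $\Hom_{H_I}(Y^\vee,-)$ are exact on tight sequences in $\mathcal{C}_I$, of left and of right modules respectively;
\item[Y2.] for each $b$, the products $\Hom(Y^\vee,H_{I,b})\cdot\Hom(Y,H_{I,b})$ span $H_{I,b}$.
\end{enumerate}
\end{dfn}

\begin{prop}
\label{prop admissible}
Admissible lattices exist.
\end{prop}
\begin{proof}
We may assume $I=S$. The conditions can be checked after completion at each $v_0\in\C^\times$. Let $\Oo$ be the completed local ring and $\mathcal{F}$ its field of fractions. If $H/(v-v_0)$ is semisimple, then $H_\Oo$ is a product of matrix algebras and any faithful lattice will do. Let $v_0$ be one of the finitely many other points.

For an irreducible $H_K$-module $E$, the element $T_{w_0}^2$ acts by $v^{2\omega(E)}$, where $\omega(E)=a(E)-a(E\otimes\mathrm{sgn})$; see \cite[\S\S9.2, 9.4]{GP} and \cite[Ch.~20]{Lus}. Thus $\omega$ is constant on two-sided cells and increases strictly as one descends in $\leq_{LR}$.

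We recall the following facts on category $\Oo$ for the rational Cherednik algebra of $W$ over the ring $\Oo$ \cite{GGOR,Rou,BE,Shan}; they are collected in \cite[\S6.1]{RSVV}. The category is equivalent to the category of modules over a split quasi-hereditary $\Oo$-algebra $Q$, and the KZ functor is multiplication by an idempotent $e$ with $eQe=H_\Oo$. Over $\mathcal{F}$ this functor is an equivalence of semisimple categories. For the appropriate sign of the Cherednik parameter, the intersections of $Q$ with the sums of the blocks of $Q\otimes\mathcal{F}$ with $\omega\geq\gamma$ form a heredity chain. Over the residue field, the standard modules are free over the ring of polynomial functions on the reflection representation, the modules killed by $e$ are the torsion modules, and there is a duality fixing each simple module. Finally, there are exact biadjoint parabolic induction and restriction functors commuting with KZ, and restriction detects supports.

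In rank one, the standard module with the larger value of $\omega$ is projective, and together with the projective representing KZ it generates the category. Inducing it, we can arrange that $Q$ has an idempotent $e'=e+\sum_se_s$ with
\[
eQe'=H_\Oo\oplus\bigoplus_sH_\Oo c_s,
\]
such that every simple module $L$ with $e'L=0$ has support of codimension at least two. An extension of such an $L$ by a standard module over the residue field splits over the polynomial ring. It then splits as an extension of Cherednik modules, by its torsion submodule.

Let $\mathcal{N}$ be the class of $\Oo$-torsion-free $Q$-modules $M$ such that $M_\mathcal{F}/M$ has no nonzero submodule killed by $e$, and $\Ext^1_Q(L,M_\mathcal{F}/M)=0$ for all simple $L$ with $e'L=0$. It contains the standard modules, and it is closed under sums, summands and extensions. For $M\in\mathcal{N}$ the two conditions give
\[
M=\Hom_{H_\Oo}(eQ,eM),\qquad M_\mathcal{F}/M=\Hom_{e'Qe'}(e'Q,e'(M_\mathcal{F}/M)).
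\]
The group $\Ext^1(M',M)$ is the cokernel of $\Hom(M',M_\mathcal{F})\to\Hom(M',M_\mathcal{F}/M)$, over $Q$ and also over $e'Qe'$. Therefore
\[
\Ext^1_Q(M',M)=\Ext^1_{e'Qe'}(e'M',e'M)\qquad(M,M'\in\mathcal{N}).
\]
Now $\Hom_{H_\Oo}(eQe',-)$ turns a tight extension of $eM'$ by $eM$ into an extension of $e'M'$ by $e'M$. So every tight extension comes from an extension of $Q$-modules, which $\Hom_{H_\Oo}(eQ,-)$ recovers.

The heredity chain induces on $H_\Oo$ the filtration by the spans of the $c_w$ with $\omega\geq\gamma$. Each layer of this filtration lies in $e\mathcal{N}$ and is a direct sum of two-sided cell modules. So the completion of every module in $\mathcal{C}_I$ lies in $e\mathcal{N}$, and $\Hom(eQ,-)$ has the exactness required in Y1. By the duality, the right standard modules of $Q$ satisfy the same two vanishing conditions. Hence the argument applies to right modules, and $(eQ)^\vee=Qe$. Property Y2 holds for $eQ$, one two-sided cell at a time, because the layers of a heredity chain are idempotent. So the KZ image of any projective generator satisfies Y1 and Y2 at $v_0$.

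At each bad point, the generic characters of the KZ images of the indecomposable projectives are unitriangular with respect to $\omega$. So if $n_E$ grows fast enough with $\omega(E)$, then $\bigoplus E^{n_E}$ is the generic fibre of the image of a projective generator at every bad point. Choose a lattice $Y$ in it with these completions.
\end{proof}

\subsection{General Coxeter groups}
Choose an admissible lattice $Y_I$ for each spherical $I$, with $Y_\emptyset=R$. For left and right $H$-modules respectively, put
\[
F(M)=\bigoplus_I\Hom_{H_I}(Y_I,M),\qquad F'(M)=\bigoplus_I\Hom_{H_I}(Y_I^\vee,M).
\]
Since $H$ is free over $H_I$, we have $F'(H)=\bigoplus_IH\otimes_{H_I}Y_I$. Define
\[
\Lambda=\End_H(F'(H))^\op=FF'(H),\qquad\Lambda_{\geq b}=FF'(H_{\geq b}),\qquad U_b=F(H_b),\qquad U_b'=F'(H_b).
\]
The summand $I=\emptyset$ makes $H$ a corner of $\Lambda$. Over $K$, we have $\Lambda_K=\varepsilon\Mat_r(H_K)\varepsilon$ for an idempotent $\varepsilon$, and $\Lambda_{\geq b}$ is the ideal of elements of $\Lambda$ with entries in $KH_{\geq b}$. By \eqref{eqn P15}, $U_b$ is a right and $U_b'$ a left $J_b\otimes R$-module.

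\begin{prop}
\label{prop Lambda}
\begin{enumerate}
\item[(a)] The map $\lambda$ extends to a filtered homomorphism $\lambda\colon\Lambda\to\Mat_n(\Omega)\otimes R$, not necessarily unital. The resulting $\Lambda$-module $J_b^n\otimes R$ is the sum of $U_b$ and a module with zero action. In particular $U_b$ is projective over $J_b\otimes R$. The mirror statements hold for a homomorphism $\rho\colon\Lambda\to\Mat_{n'}(\Omega^\op)\otimes R$ extending $h\mapsto\lambda(h^\flat)$, and for $U_b'$.
\item[(b)] The layer $\Lambda_b$ is the algebra of the context $(U_b,U_b')$ over $J_b\otimes R$, with pairing \eqref{eqn product}.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $M$ be an $\Omega_I$-module, and view $M\otimes R$ as an $H_I$-module through $\lambda$. The kernel of $T_s-v$ is $D_sM\otimes R$. So exact sequences of $\Omega_I$-modules give tight sequences. By \eqref{eqn OmegaI}, $M$ is filtered by $J_{I,b}$-modules on which $H_I$ acts through $\phi_b$. Hence $M\otimes R\in\mathcal{C}_I$. This applies in particular to based $H_I$-modules, and so
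\begin{equation}
\label{eqn based exact}
\Hom(Y_I,-)\text{ and }\Hom(Y_I^\vee,-)\text{ are exact on sequences of based modules.}
\end{equation}
The functor $M\mapsto\Hom_{H_I}(Y_I,M\otimes R)$ is exact and commutes with sums. It is therefore $P_I\otimes_{\Omega_I}-$, where $P_I=\Hom_{H_I}(Y_I,\Omega_I\otimes R)$. This module is filtered by the modules $\Hom(Y_I,H_{I,b})\otimes_{J_{I,b}}1_b\Omega_I$, so it is finitely generated and projective over $\Omega_I\otimes R$. Write each $P_I$ as a summand of a free module, in the trivial way for $I=\emptyset$. Then $F(\Omega\otimes R)=\bigoplus_IP_I\otimes_{\Omega_I}\Omega$ is a summand of $\Omega^n\otimes R$. The action of $\Lambda$ on it gives $\lambda$. That $\lambda$ is filtered can be checked over $K$. Finally $F(\Omega\otimes R)\otimes_\Omega J_b=F(H_b)$.

(b) By \eqref{eqn based exact}, the sequence
\[
0\to F'(H_{>b})\to F'(H_{\geq b})\to F'(H_b)\to0
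\]
is exact. It is tight as a sequence of left modules, because the kernels of $T_s-v$ are obtained by applying $F'$ to the based right modules $D_sH_{>b}$, $D_sH_{\geq b}$ and $D_sH_b$. By \eqref{eqn P15}, $H_b=H_b\otimes_{J_b\otimes R}H_b$ as an $H$-bimodule. So $F'(H_b)=H_b\otimes_{J_b\otimes R}U_b'$. As $U_b'$ is projective, this left module lies in every $\mathcal{C}_I$. By descending induction so does $F'(H_{\geq b})$. Now Y1 gives $\Lambda_b=FF'(H_b)=U_b\otimes_{J_b\otimes R}U_b'$. The formula for the product can be checked over $K$. The pairing takes values in $H_b$ because it is multiplication in $\Lambda_b$ followed by projection to the corner $H_b$.
\end{proof}

The same constructions apply to $\Lambda_I=\End_{H_I}(H_I\oplus Y_I)^\op$, with $\Omega_I$ in place of $\Omega$. We use the same embeddings of the $P_I$ into free modules. Then the filtered homomorphism $\Lambda_I\to\Lambda$ commutes with $\lambda$ and $\rho$. (For $I=\emptyset$ we take $\Lambda_I=R$.) By Y2, the contexts of $\Lambda_I$ are full.

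\section{Fullness of the layers}
\label{section full}
Let $\mathfrak{a}_b\subset J_b\otimes R$ be the ideal spanned by the values of the pairing between $U_b'$ and $U_b$.

\begin{theorem}
\label{thm full}
For every $W$, every choice of admissible lattices and every $b$, we have $\mathfrak{a}_b=J_b\otimes R$.
\end{theorem}

The group $W$ acts properly on a contractible complex of finite dimension. So the ranks of its free abelian subgroups have a finite maximum $\mathrm{rk}(W)$. We prove the theorem by induction on $\mathrm{rk}(W)$. The inductive hypothesis will show that the quotient by $\mathfrak{a}_b$ has a nonzero character if it is nonzero, and Proposition \ref{prop local} will rule this out.

We use the inductive hypothesis in the following form.

\begin{lem}
\label{lem factor}
Suppose Theorem \ref{thm full} holds for $W$. Let $X,X'\subset W$ be closed under descent in $\leq_R$ and $\leq_L$ respectively. Then $H_{X\cap X'}$ is spanned by $F'(H_X)\cdot F(H_{X'})$.
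\end{lem}
\begin{proof}
The products lie in $H_X\cap H_{X'}$. Let $w\in X\cap X'$ have level $b$, with $t_w=t_dt_wt_{d'}$. Then $t_w$ is a sum of pairings of elements of $t_dU_b'$ and $U_bt_{d'}$. By \eqref{eqn based exact} these elements lift to $F'(H_X\cap H_{\geq b})$ and $F(H_{X'}\cap H_{\geq b})$. This gives $c_w$ modulo $H_{X\cap X'}\cap H_{>b}$. We finish by descending induction on $b$.
\end{proof}

\subsection{Long elements}

\begin{prop}
\label{prop finite}
Suppose Theorem \ref{thm full} holds for Coxeter groups $W'$ with $\mathrm{rk}(W')<\mathrm{rk}(W)$. Then for distinguished $d,d'$ of level $b$, the $R$-module $t_d\big((J_b\otimes R)/\mathfrak{a}_b\big)t_{d'}$ is finitely generated.
\end{prop}

The idea is to cut a long element $w$ in the middle into two factors of level $b$. The obstruction comes from walls that stay close to both $1$ and $w$. These generate a smaller Coxeter group, to which Lemma \ref{lem factor} applies.

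\begin{proof}
\emph{Step 1: a potential.} Let $\hgt$ be the linear form equal to $1$ on the simple roots. Positive roots have height at least $1$, and only finitely many have height below a given bound. The map $\sigma(w)=\sum_{\beta\in\Inv(w)}\beta$ satisfies $\sigma(xy)=\sigma(x)+x\sigma(y)$. By induction on the depth of $\beta$, it follows that $\sigma(s_\beta)=\hgt(\beta)\beta$. So $f=\hgt\circ\,\sigma$ satisfies $f\geq\ell$ and
\begin{equation}
\label{eqn potential}
f(s_\beta w)-f(w)=\hgt(\beta)\hgt(w^{-1}\beta).
\end{equation}
In particular $f$ is strictly increasing for the Bruhat order. It suffices to show that all but finitely many $w$ with $t_w=t_dt_wt_{d'}$ satisfy
\begin{equation}
\label{eqn goal}
t_w\in\mathfrak{a}_b+\sum_{a(g)=b,\ f(g)<f(w)}Rt_g .
\end{equation}
Suppose that \eqref{eqn goal} fails for distinct elements $w_1,w_2,\dots$.

\emph{Step 2: a reflection subgroup.} Pass to a subsequence such that, for each root $\beta$, either $w_n^{-1}\beta$ is eventually constant or its height tends to $+\infty$ or $-\infty$. Let $\Phi_0$ be the set of roots of the first kind. It contains every root in its linear span, so it is the root system of a reflection subgroup $\W$. We may assume that the restriction of $w_n^{-1}$ to $\Phi_0$ does not depend on $n$.

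By \cite{Dyer90}, $\W$ is a Coxeter group whose positive roots are the positive roots in $\Phi_0$. Write $|r|$ for its length function. We have $w_n=uz_n$, where $u\in\W$ is fixed and $z_n^{-1}$ preserves the signs of the roots in $\Phi_0$. By the choice of $\Phi_0$,
\begin{equation}
\label{eqn cost}
\min_{\beta\in\Phi\setminus\Phi_0}|\hgt(\beta)\hgt(z_n^{-1}\beta)|\to\infty .
\end{equation}
The pointwise stabilizer of $\Phi_0$ contains all $z_nz_m^{-1}$. Since $W$ is virtually torsion-free, this stabilizer contains an element of infinite order. It commutes with $\W$ and meets $\W$ trivially. Let $W'$ be a standard parabolic subgroup of $\W$ of finite rank containing $u$. Then $\mathrm{rk}(W')<\mathrm{rk}(W)$.

From now on we drop the index $n$. Each statement concerns finitely many fixed elements $r\in W'$ and is asserted for large $n$.

\emph{Step 3: midpoints.} Let $P$ be a spherical set of simple reflections of $W'$, and let $t>0$. Consider the point $m$ of the Tits cone given by
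\[
m(\beta)=\sum_{k\in W'_P}\hgt(k\beta)+t\sum_{k\in W'_P}\hgt(z^{-1}k\beta).
\]
On the positive roots of $\Phi_0$ it is nonnegative, and it vanishes exactly on the roots of $W'_P$.

Let $\beta$ be a positive root outside $\Phi_0$. Unless $\beta$ lies in a fixed finite set, the first sum is $\hgt(\beta)$ times a factor in $[1,C]$, for a constant $C$. The elements $z^{-1}kz$ do not depend on $n$. So unless $z^{-1}\beta$ lies in a fixed finite set, the second sum is $\hgt(z^{-1}\beta)$ times such a factor. In either exceptional case the other term dominates, by \eqref{eqn cost}. Thus $m(\beta)>0$ if $\beta\notin\Inv(z)$, while for $\beta\in\Inv(z)$
\[
m(\beta)>0\ \text{ if }\ Ct|\hgt(z^{-1}\beta)|<\hgt(\beta),\qquad
m(\beta)<0\ \text{ if }\ t|\hgt(z^{-1}\beta)|>C\hgt(\beta).
\]
Taking $t$ outside a countable set, we may assume that $m$ vanishes on no root outside $\Phi_0$.

Define the \emph{midpoint} $x=x(P,t)$ by $\Inv(x)=\{\beta>0:m(\beta)<0\}$. It has the following properties.
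\begin{enumerate}
\item[M1.] $x$ is a prefix of $z$, and $x^{-1}Px\subset S$.
\item[M2.] For each fixed finite set $\Psi$ of roots, $\Inv(x)\cap\Psi=\Inv(z)\cap\Psi$.
\item[M3.] $x(P,t)$ is a prefix of $x(P',t')$ if $t'/t$ is large enough.
\end{enumerate}
For the second part of M1, note that $x^{-1}m$ is dominant with stabilizer $x^{-1}W'_Px$, and that $x^{-1}$ preserves signs on $\Phi_0$. The construction is symmetric under inversion: $z^{-1}x$ is a midpoint for $z^{-1}$ and $z^{-1}\W z$, with parameter $t^{-1}$. In Step 4 we also allow $x=z$, with $P=\emptyset$.

\emph{Step 4: comparison of Hecke algebras.} The number $\ell(rx)-\ell(x)$ depends only on $\Inv(x)\cap\Inv(r^{-1})$. By M2 it is the same for all midpoints. If $\varsigma$ is a simple reflection of $W'$ with $|r\varsigma|>|r|$, choose a midpoint with $s=x^{-1}\varsigma x\in S$. Then $r\varsigma x=rxs>rx$. By induction,
\begin{equation}
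\label{eqn length}
\ell(rx)=\ell(x)+|r| .
\end{equation}
In particular, if $x$ is a prefix of a midpoint $x'$, then $rx$ is a prefix of $rx'$.

Call $g$ \emph{$x$-negligible} if $g\notin\W x$ and $g\leq rx$ for some fixed $r\in W'$. Consider a chain descending from $rz$ by reflections. As long as the reflections lie in $\W$, it comes from a descending chain in $W'$. At the first reflection outside $\W$, the potential drops by an amount tending to infinity, by \eqref{eqn potential} and \eqref{eqn cost}. But $f(rz)-f(z)$ does not depend on $n$, and $f\geq f(z)$ on $\W z$. Therefore
\begin{equation}
\label{eqn negligible}
f(g)<f(z)\leq f(uz)\quad\text{for all $z$-negligible }g,
\end{equation}
and for $r'\in\W$ we have $r'z\leq rz$ if and only if $r'\leq r$. The last statement holds for any midpoint $x$, since $r'x\leq rx$ implies $r'z\leq rz$.

For $r'\leq r$, the interval $[r',r]$ embeds in $[r'x,rx]$, preserving ranks by \eqref{eqn length}. In a Bruhat interval, every subinterval of length two has four elements, and any two maximal chains are connected by changing one element at a time \cite[\S2.7]{BB}. So the embedding is onto. It follows that anything below an $x$-negligible element is $x$-negligible.

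The Kazhdan--Lusztig $R$-polynomial of a pair is unchanged if both elements are multiplied on the right by a common ascent. So the $R$-polynomial of $(r'x,rx)$ does not depend on $x$. Choosing $x$ with $x^{-1}\varsigma x\in S$ shows that it satisfies the defining recursion for $W'$. Hence the Kazhdan--Lusztig polynomials agree too. Let $H'$ be the Hecke algebra of $W'$, and define $\iota_x\colon H'\to H$ by $T_r\mapsto T_{rx}$. We have shown that
\begin{equation}
\label{eqn KL}
c_{rx}=\iota_x(c_r)+(x\text{-negligible terms}).
\end{equation}

Let $x$ be a prefix of a midpoint $x'=xa$. Then $\iota_x(h)T_a=\iota_{x'}(h)$. If $g$ is $x$-negligible, then every term of $T_gT_a$ is $x'$-negligible. Indeed, such a term is indexed by an element below some $rx'$. If this element were $r'x'=r'xa$, the lifting property would give $r'x\leq g$, so that $g\in\W x$. Moreover, if $s=x^{-1}\varsigma x\in S$, then $\iota_x(h)T_s=\iota_x(hT_\varsigma)$, and right multiplication by $T_s$ preserves the $x$-negligible terms.

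Now let $x\neq z$ be a midpoint, and let $r'=\varsigma_1\cdots\varsigma_k$ be reduced in $W'$. By M3 there are midpoints $x=x_0,x_1,\dots,x_k,x_{k+1}=z$, each a prefix of the next, with $s_j=x_j^{-1}\varsigma_jx_j\in S$. Put $a_j=x_j^{-1}x_{j+1}$. Then
\[
x^{-1}r'z=a_0s_1a_1\cdots s_ka_k,
\]
and the lengths add by \eqref{eqn length}. So $\iota_x(h)T_{x^{-1}r'z}=\iota_z(hT_{r'})$. If $g$ is $x$-negligible, then $T_gT_{x^{-1}r'z}$ has only $z$-negligible terms. The same is true of $T_gT_{g'}$ for $g'\leq x^{-1}r'z$, because its terms lie below the largest term of $T_gT_{x^{-1}r'z}$. Put $\iota_x'(T_{r'})=T_{x^{-1}r'z}$, and define negligible terms for $\iota'_x$ by inversion. With the mirror statements, we obtain
\begin{equation}
\label{eqn multiplicative}
\big(\iota_x(h)+\text{negligible}\big)\big(\iota_x'(h')+\text{negligible}\big)=\iota_z(hh')+(z\text{-negligible terms}).
\end{equation}

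\emph{Step 5: factorization.} Let $X$ be a good cone of level $\geq b$ containing $d$. By Lemma \ref{lem locality}, membership in $X$ depends on finitely many roots. So by M2, the set
\[
\mathcal{X}=\{r\in W':rx\in X\text{ for large }n\}
\]
does not depend on the midpoint $x$, and for $r\notin\mathcal{X}$ we have $rx\notin X$ for large $n$. It contains $u$. It is closed under descent in $\leq_R$ in $W'$: if $c_{r'}$ occurs in $c_rc_\varsigma$ and $s=x^{-1}\varsigma x\in S$, then $c_{r'x}$ occurs in $c_{rx}c_s$ by \eqref{eqn KL}. In the same way, the inverse $X'$ of a good cone containing $d'$ gives a set $\mathcal{X}'\ni u$, closed under descent in $\leq_L$.

For each spherical $P$ fix a midpoint $x=x(P,t)$. Pass to a subsequence on which the bijection from $P$ to $I=x^{-1}Px$ is constant. Let $Y_P$ be the transport of $Y_I$. By Lemma \ref{lem factor} for $W'$, the element $c_u\in H'$ is a finite sum of products $m\cdot m'$ with $m\colon Y_P^\vee\to H'_{\mathcal{X}}$ and $m'\colon Y_P\to H'_{\mathcal{X}'}$.

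Consider one such $m$. Choose a finite lower Bruhat set $\mathcal{U}\subset W'$, stable under right multiplication by $W'_P$, that supports its image. The $c_g$ with $g\in X$ and $g\leq rx$ for some $r\in\mathcal{U}$ span a based right $H_I$-submodule of $H_{\geq b}$. The negligible $g$ span a based submodule of it. By \eqref{eqn KL} the quotient is $H'_{\mathcal{X}\cap\mathcal{U}}$. So by \eqref{eqn based exact}, $m$ lifts to $\tilde m\colon Y_I^\vee\to H_{\geq b}$, equal to $\iota_x\circ m$ up to negligible terms. Lift $m'$ in the same way. By \eqref{eqn product}, \eqref{eqn multiplicative} and \eqref{eqn KL},
\[
\sum\tilde m\cdot\tilde m'=c_{uz}+(z\text{-negligible terms}).
\]
The left side lies in $H_{\geq b}$ and maps into $\mathfrak{a}_b$. The negligible terms are combinations of $c_g$ with $g$ negligible. By \eqref{eqn negligible}, we get \eqref{eqn goal} for $w_n=uz$, a contradiction.
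\end{proof}

\subsection{Proof of Theorem \ref{thm full}}
By induction on $\mathrm{rk}(W)$, Proposition \ref{prop finite} applies to $W$. We now use ascending induction on $b$. For $c<b$ the context $(U_c,U_c')$ is full. By Proposition \ref{prop Lambda}, $\tr_{U_c}$ is the composite of $\lambda$ with the trace map of $\Mat_n(\Omega_c)\otimes R$. Both trace maps are isomorphisms. So by the five lemma, $\lambda$ induces an isomorphism $\HH_*(\Lambda_{<b})\simeq\HH_*(A_{<b}\otimes R)$. We obtain a commutative diagram with exact rows
\[
\begin{array}{ccccccc}
\HH_1(\Lambda_{<b})&\to&\Lambda_b/[\Lambda_{\leq b},\Lambda_b]&\to&\HH_0(\Lambda_{\leq b})&\to&\HH_0(\Lambda_{<b})\\[2pt]
\downarrow\wr&&\downarrow\tr_{U_b}&&\downarrow&&\downarrow\wr\\[2pt]
\HH_1(A_{<b}\otimes R)&\to&\HH_0(J_b\otimes R)&\to&\HH_0(A_{\leq b}\otimes R)&\to&\HH_0(A_{<b}\otimes R).
\end{array}
\]
The top row is the relative sequence of an ideal in a unital algebra, and needs no H-unitality.

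Let $d$ be distinguished of level $b$. By Proposition \ref{prop A}, $t_d\in A_{\leq b}$ is the image of $p_X$ for a good cone $X$. By Proposition \ref{prop local}, its class is a sum of classes from the $J_I$. These come from $\HH_0(\Lambda_I)$, since the contexts of $\Lambda_I$ are full. So the class of $t_d$ is in the image of the third vertical map. A diagram chase shows that $[t_d]\in\HH_0(J_b\otimes R)$ is in the image of $\tr_{U_b}$. That is,
\begin{equation}
\label{eqn commutator}
t_d\in\mathfrak{a}_b+[J_b\otimes R,J_b\otimes R].
\end{equation}

Suppose that $B=(J_b\otimes R)/\mathfrak{a}_b$ is nonzero. Then some $t_d$ is nonzero in $B$. By Proposition \ref{prop finite}, $t_dBt_d$ has a nonzero finite-dimensional module $E_0$. Put $E=Bt_d\otimes_{t_dBt_d}E_0$. By the same proposition every $t_{d'}E$ is finite-dimensional, so $E$ has a character. This is a trace on $J_b\otimes R$ that vanishes on $\mathfrak{a}_b$ and takes the value $\dim E_0$ on $t_d$. This contradicts \eqref{eqn commutator}. \qed

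\section{The degree operator}
\label{section degree}

\subsection{Hochschild homology on $\mathbb{P}^1$}
A \emph{triple} $\mathbf{B}=(B,B_\infty,B_0)$ consists of a torsion-free $R$-algebra $B$ and subalgebras $B_\infty,B_0$ of $B_K$ over $\Oo_\infty,\Oo_0$. Units need not exist or agree. Let $\G_*(\mathbf{B})$ be the homology of the mapping fibre of
\[
C(B)\oplus C(B_\infty)\oplus C(B_0)\to C(B_K)\oplus C(B_K),\qquad(y,y_\infty,y_0)\mapsto(y-y_\infty,\,y-y_0).
\]
The Hochschild complexes are still taken over $\C$. For $\mathbf{O}=(R,\Oo_\infty,\Oo_0)$, the Hochschild--Kostant--Rosenberg theorem shows that $\G_*(\mathbf{O})$ is concentrated in degree $0$, where it is
\[
H^0(\mathbb{P}^1,\Oo_{\mathbb{P}^1})\oplus H^1(\mathbb{P}^1,\Omega^1_{\mathbb{P}^1})=\C\oplus\C\epsilon .
\]
By the K\"unneth formula, $\G_*(D\otimes\mathbf{O})=\HH_*(D)\oplus\HH_*(D)\epsilon$, naturally in the H-unital algebra $D$.

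Consider the filtered triple $\mathbf{\Lambda}=(\Lambda,H^\circ,\overline{H^\circ})$, where the bar is the bar involution. By Propositions \ref{prop Omega} and \ref{prop Lambda} and bar symmetry, we have filtered maps of triples
\[
\Mat_n(\Omega)\otimes\mathbf{O}\xleftarrow{\ \lambda\ }\mathbf{\Lambda}\xrightarrow{\ \rho\ }\Mat_{n'}(\Omega^\op)\otimes\mathbf{O}.
\]
Embed $A$ in $\Omega^\op$ by transposition. Using \eqref{eqn A Omega}, we get two maps
\begin{equation}
\label{eqn two maps}
\lambda_*,\rho_*\colon\G_*(\mathbf{\Lambda}_{\geq i}/\mathbf{\Lambda}_{>j})\to\HH_*(A_{\geq i}/A_{>j})\otimes(\C\oplus\C\epsilon).
\end{equation}

\begin{prop}
\label{prop degree}
The maps \eqref{eqn two maps} are isomorphisms, compatible with the long exact sequences. For a normalization of $\epsilon$ independent of $W$ and $b$, on the layer $i=j=b$ we have $\rho_*\lambda_*^{-1}(y)=y+2b\,y\epsilon$ for all $y\in\HH_*(J_b)$.
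\end{prop}
\begin{proof}
By Theorem \ref{thm full}, $\Lambda_b$ and $\Lambda_b\otimes K$ are algebras of full contexts. So is $H_b\otimes K$, since over $K$ the modules $U_b$ and $U_b'$ are summands of sums of copies of $H_b$.

By Proposition \ref{prop A}(a), $H_b^\circ$ is the algebra of the context $(J_b\otimes\Oo_\infty,\,v^{-b}J_b\otimes\Oo_\infty)$, paired by the product in $H_b$. Let $\mathfrak{b}$ be the ideal spanned by this pairing. Modulo $v^{-1}$ the pairing is the product in $J_b$. So $t_d=t_d^{k+1}\in\mathfrak{b}+v^{-k}t_d(J_b\otimes\Oo_\infty)$ for all $k$. By fullness over $K$, $v^{-k}t_d\in\mathfrak{b}$ for large $k$. Hence this context is full. So is the context $(J_b\otimes\Oo_0,\,v^bJ_b\otimes\Oo_0)$ at $0$.

Thus all the algebras in the triple $\mathbf{\Lambda}_b$ are H-unital, which gives the long exact sequences. The definition of the trace map applies to triples of modules. By Proposition \ref{prop Lambda}(a), on the $b$-th layer $\lambda_*$ and $\rho_*$ are the trace maps of
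\[
(U_b,\ J_b\otimes\Oo_\infty,\ J_b\otimes\Oo_0)\qquad\text{and}\qquad(U_b',\ J_b\otimes\Oo_\infty,\ J_b\otimes\Oo_0)
\]
respectively, the second being a triple of left $J_b$-modules.

Let $(\mathbf{U},\mathbf{U}')$ be the triple of contexts just described, and put $\mathbf{J}=J_b\otimes\mathbf{O}$. The first triple of modules above is $\mathbf{U}$. The second is $\mathbf{U}'\otimes\mathcal{L}$, where
\[
\mathcal{L}=(R,\ v^b\Oo_\infty,\ v^{-b}\Oo_0)
\]
is the line bundle of degree $2b$. Form the triple of algebras $\mathbf{L}=(\mathbf{J}\oplus\mathbf{U})\otimes_{\mathbf{J}}(\mathbf{J}\oplus\mathbf{U}')$. By Lemma \ref{lem Morita}, the inclusions of its corners $\mathbf{J}$ and $\mathbf{\Lambda}_b$ are isomorphisms on $\G_*$. It acts on $\mathbf{J}\oplus\mathbf{U}$ and on $(\mathbf{J}\oplus\mathbf{U}')\otimes\mathcal{L}$. On the corner $\mathbf{\Lambda}_b$, the two trace maps are $\lambda_*$ and $\rho_*$. On the corner $\mathbf{J}$, they are the identity and $\tr_{\mathbf{J}\otimes\mathcal{L}}$. So $\lambda_*$ is an isomorphism, and $\rho_*\lambda_*^{-1}=\tr_{\mathbf{J}\otimes\mathcal{L}}$.

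By the K\"unneth formula the last map is multiplication by the Chern character of $\mathcal{L}$, or of its dual. The transition functions $v^{b}$ and $v^{-b}$ contribute the forms $b\,dv/v$ at $\infty$ and $-b\,dv/v$ at $0$, whose residues add up to $-2b$. So the map is multiplication by $1+2b\epsilon$, for the appropriate normalization of $\epsilon$. The five lemma finishes the proof.
\end{proof}

Define $\Theta\in\End\HH_*(A_{\geq i}/A_{>j})$ by letting $\Theta(y)$ be the coefficient of $\epsilon$ in $\rho_*\lambda_*^{-1}(y)$. These operators commute with all the maps in the long exact sequences, and $\Theta=2b$ on $\HH_*(J_b)$. Hence $\Theta$ is annihilated by $\prod_{i\leq c\leq j}(\Theta-2c)$. The source and target of each connecting map have no eigenvalue in common, so we obtain

\begin{cor}
\label{cor splitting}
All the connecting maps vanish, and $\HH_*(A_{\geq i}/A_{>j})=\bigoplus_{i\leq b\leq j}\HH_*(J_b)$, where $\HH_*(J_b)$ is identified with the $2b$-eigenspace of $\Theta$.
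\end{cor}

For spherical $I$, the same construction with $\Lambda_I$ and $\Omega_I$ gives an operator $\Theta$ on $\HH_0(J_{I,\leq b})$, for which Corollary \ref{cor splitting} holds. Since $\Lambda_I\to\Lambda$ commutes with $\lambda$ and $\rho$, the map $\HH_0(J_{I,\leq b})\to\HH_0(A_{\leq b})$ commutes with $\Theta$.

\subsection{The main theorems}

\begin{theorem}
\label{thm cocentre}
For every distinguished involution $d$ we have $t_d\in[J,J]+\sum_IJ_I$, with $I$ running over the spherical subsets of $S$.
\end{theorem}
\begin{proof}
Let $b=a(d)$. By Propositions \ref{prop A} and \ref{prop local}, the class of $t_d$ in $\HH_0(A_{\leq b})$ is the sum of the images of classes $y_I\in\HH_0(J_{I,\leq b})$. Apply the projection onto the $2b$-eigenspace, which is a polynomial in $\Theta$. It fixes the class of $t_d$ and sends $y_I$ into $\HH_0(J_{I,b})$. By Corollary \ref{cor splitting}, $\HH_0(J_b)$ injects into $\HH_0(A_{\leq b})$. So the resulting identity holds in $\HH_0(J_b)$.
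\end{proof}

\begin{theorem}
\label{thm cells}
Every two-sided cell of $W$ meets a finite standard parabolic subgroup.
\end{theorem}
\begin{proof}
If a cell $\cc$ met no finite $W_I$, then the trace $\tau_\cc$ would vanish on every $J_I$ with $I$ spherical. But $\tau_\cc(t_d)=1$ for any distinguished $d\in\cc$. This contradicts Theorem \ref{thm cocentre}.
\end{proof}

\section{Further applications}
\label{section applications}

\subsection{The number of two-sided cells}

\begin{cor}
Every value of the $a$-function of $W$ is attained on a finite parabolic subgroup. The number of two-sided cells is at most the number of conjugacy classes of elements of finite order in $W$.
\end{cor}
\begin{proof}
The first claim follows from Theorem \ref{thm cells}. Let $\mathcal{V}\subset\HH_0(A)$ be the span of the images of the $J_I$. It is stable under $\Theta$. By Theorem \ref{thm cocentre}, under the identification $\HH_0(A)=\HH_0(J)$ it contains the classes of all the $t_d$. So its dimension is at least the number of two-sided cells. On the other hand, $\mathcal{V}\otimes K$ is spanned by the images of the $H_I$ under $\lambda$. By Proposition \ref{prop class}, it is spanned by the images of the $T_C$ with $C$ of finite order.
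\end{proof}

\subsection{Cell ideals and Hochschild homology}

\begin{cor}
Let $v_0\in\C^\times$ be such that $H_I/(v-v_0)$ is semisimple for every spherical $I$. This holds if $v_0=1$ or if $v_0$ is not a root of unity. Put $H(v_0)=H/(v-v_0)$.
\begin{enumerate}
\item[(a)] If $X\subset W$ is closed under descent in $\leq_{LR}$, then the image of $H_X$ in $H(v_0)$ is an idempotent ideal.
\item[(b)] We have $\HH_*(H(v_0))\simeq\HH_*(J)$.
\end{enumerate}
\end{cor}
\begin{proof}
Near $v_0$ the lattices $Y_I$ are projective, so $U_b$ and $U_b'$ are summands of sums of copies of $H_b$. By Theorem \ref{thm full}, the layer $H(v_0)_b$ is the algebra of a full context over $J_b$. Its summand for each two-sided cell is therefore idempotent, and (a) follows by descending induction on $b$. By Lemma \ref{lem Morita} and the five lemma, $\lambda\colon H(v_0)\to\Omega$ is an isomorphism on $\HH_*$. Now (b) follows from \eqref{eqn A Omega} and Corollary \ref{cor splitting}.
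\end{proof}

\end{document}
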